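# Which real numbers are Turán densities?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the set of Turán densities of hypergraphs. A number $\alpha\in[0,1)$ is the Turán density of a finite family of uniform hypergraphs if and only if a nondeterministic algorithm can approximate it from below, to within $1/n$, in time polynomial in $n$. In that case $\alpha$ is the Turán density of a single $r$-graph for every sufficiently large $r$. If $\alpha>0$, this $r$-graph can be chosen to have infinite stability number.

## 1. Introduction

Let $\Pi^{(r)}\subseteq\Pi^{(r)}_{\rm fin}\subseteq\Pi^{(r)}_\infty$ be the sets of Turán densities $\pi(\mathcal F)=\lim_n \mathrm{ex}(n,\mathcal F)/\binom nr$ of single $r$-graphs, of nonempty finite families, and of arbitrary families. Forbidden hypergraphs always have an edge. The Erdős–Stone–Simonovits theorem gives $\Pi^{(2)}=\Pi^{(2)}_{\rm fin}=\{0,\frac12,\frac23,\dots\}$. We describe the values that occur for hypergraphs when the uniformity may vary.

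**Previous results.**

- *Finite families.* Baber and Talbot [3] and Pikhurko [18] found irrational densities. Grosu [9] studied the algebraic structure of the densities over all uniformities. Liu and Pikhurko [16] obtained unbounded algebraic degree. Li, Liu and Liu obtained transcendental values (see [13, §1]).
- *Single hypergraphs.* Ai, Ding, Liu and Yang [1] obtained unbounded algebraic degree, and Xiao and Yang [19] obtained densities generating prescribed number fields. Li and Liu [13] proved that equality with a fixed rational is undecidable, even for a single 3-graph.
- *Infinite families.* Liu and Pikhurko [17] found intervals in $\Pi_\infty^{(r)}$. Li, Liu and Mubayi proved that $[r!/r^r,1]\subseteq\Pi^{(r)}_\infty$ for large $r$ (see [14, §1]). Li and Liu [13] characterized the densities of effectively enumerated families.
- *Stability.* The stability number is the least number of constructions needed to approximate all near-extremal hypergraphs in edit distance. Liu and Mubayi [15] solved the first Turán problem with stability number greater than one. Infinite stability number was attained by a finite family in [10] and by a single 3-graph in [12].

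To our knowledge, no characterization was known for finite families or for single hypergraphs. It was not even known that every rational in $(0,1)$ occurs.

**Definition.** For a positive integer $C$, let $\mathcal N_C$ be the set of reals $\alpha$ for which there is a nondeterministic Turing machine that, on input $n$,

- runs in time $O(n^C)$,
- outputs a rational number at most $\alpha$ on every branch, and
- outputs a number at least $\alpha-1/n$ on some branch.

Put $\mathcal N=\bigcup_C\mathcal N_C$.

The machine has time exponential in the number of digits requested. So $\mathcal N_1$ contains all real algebraic numbers, as well as $1/e$, $\ln 2$ and $\pi/4$.

**Theorem 1.** *For $\alpha\in[0,1)$ the following are equivalent.*

*(a) $\alpha\in\Pi^{(r)}_{\rm fin}$ for some $r$.*

*(b) $\alpha\in\mathcal N$.*

*(c) $\alpha\in\Pi^{(r)}$ for all sufficiently large $r$.*

The main implication holds in the following uniform form.

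**Theorem 2.** *For every $C$ and every $\eta>0$ there is $r_0$ with the following property. For all $r\ge r_0$ and all $\alpha\in\mathcal N_C\cap[\eta,1-\eta]$, there is an $r$-graph $F$ with $\pi(F)=\alpha$ and with infinite stability number.*

Thus every Turán density of a finite family is the Turán density of a single hypergraph, possibly of larger uniformity. For one fixed $r$, the set $\Pi^{(r)}$ contains all algebraic numbers in $[0.01,0.99]$ together with $1/e$, $\ln2$ and $\pi/4$.

Complexity theory is unavoidable in this description. Write $\mathsf{NE}=\mathsf{NTIME}(2^{O(n)})$.

**Corollary 3.** *The set $(0,1)\cap\bigcup_r\Pi^{(r)}$ is closed under $\alpha\mapsto1-\alpha$ if and only if $\mathsf{NE}=\mathsf{coNE}$.*

We do not determine $\Pi^{(r)}$ for any fixed $r\geq 3$.

**Method.** As in [15, 18], we build the extremal object first and then forbid bounded configurations that do not fit into it. Our object contains a proof that its own density is at most $\alpha$. The difficulty is that deleting edges can damage this proof. We use probabilistically checkable proofs to show that deleting an $\varepsilon$-fraction of the proof gains only $O(\varepsilon)$ (Section 3). We encode this in a hypergraph of density exactly $\alpha$ (Section 4), and combine all obstructions into one (Section 5).

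Several ingredients have precedents. Encoding computations by tableaux follows the solution of the spectrum problem [7, 11], and appears for Turán problems in [13]. Storing information in a choice of balanced cuts is the idea behind the crossed blowups of [10]. Categorical products produce single forbidden hypergraphs in [12, 13]. Our argument about colourings of products is a variant of those in [5, 8].

## 2. Preliminaries and the easy implications

Write $F\to H$ if there is a homomorphism from $F$ to $H$. Let $H_S$ denote the link of a vertex set $S$ in $H$.

For a $k$-graph $H$ and a probability vector $x$ on its vertices, let $P_H(x)=k!\sum_{e\in H}\prod_{v\in e}x_v$. This is the probability that $k$ independent vertices form an edge. Let $\lambda(H)=\max_xP_H(x)$. For the complete $k$-graph on $n$ vertices this equals $\lambda_n^k=\prod_{i<k}(1-i/n)$. Note that
$$\lambda_n^k=(1-1/n)^{k-1}\lambda_{n-1}^{k-1}.\tag{1}$$

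We use three standard facts. For the first two see, for example, [13, §2].

**(F1)** $\pi(\mathcal F)$ is the supremum of $\lambda(H)$ over the finite $H$ that receive no homomorphism from a member of $\mathcal F$.

**(F2)** Call $H$ *critical* if every pair of its vertices lies in an edge and it has an optimal vector $x$ of full support. Every nonempty $k$-graph has a critical induced subgraph with the same $\lambda$. In a critical $k$-graph, Lagrange multipliers give $P_{H_v}(x)=\lambda(H)$ for every $v$. Since $kx_vP_{H_v}(x)\le P_H(x)$, it follows that $x_v\le1/k$.

**(F3)** (Andrásfai–Erdős–Sós [2].) A $K_{t+1}$-free graph with positive vertex weights summing to 1, in which every neighbourhood has weight greater than $\frac{3t-4}{3t-1}$, is $t$-partite. This weighted form follows from the usual one by taking blowups.

*Proof of Theorem 1 from Theorem 2.* The implication (c)⇒(a) is trivial. Theorem 2 gives (b)⇒(c) for $\alpha>0$, and a single edge has Turán density $0$.

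For (a)⇒(b), let $\alpha=\pi(\mathcal F)$. On input $n$, guess an $r$-graph $G$ on $n'=r^2n$ vertices. Check in polynomial time that no member of $\mathcal F$ maps to $G$. If so, output $r!|G|/n'^r$, and otherwise output $0$. By (F1) every output is at most $\alpha$.

Sampling $n'$ independent vertices from the weighted hypergraphs in (F1) shows that some valid $G$ has at least $\alpha\binom{n'}r$ edges. Its output is at least $\alpha\lambda^r_{n'}\ge\alpha-1/n$. ∎

## 3. Verifying a real number in the presence of erasures

A *signature* consists of finitely many sorts and finitely many symbols. Each symbol $R$ has a nonempty set $I_R$ of sorts and a finite set of values. A *model* $M$ assigns a probability space to each sort. It assigns to each $R$ a measurable function with one argument from each sort in $I_R$.

A *fact* of $M$ is a true statement $R(\bar x)=\sigma$. A set of facts is *realizable* in a model $M^*$ if some sort-preserving map of points, not necessarily injective, carries them to facts of $M^*$.

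A *statistic* is given by an integer $h$ and a rational-valued function $\varphi$. Draw $h$ independent points from each sort, apply $\varphi$ to the table of values of all symbols on these points, and put $\Phi(M)=\mathbb E\varphi$.

**Proposition 4.** *For every $C$ there are a signature, a statistic $\Phi$ and a constant $K$ with the following property. For every $\beta\in\mathcal N_C\cap[0,1)$ there are a model $M^*$ on atomless spaces and an integer $b$ such that:*

*(i) $\Phi(M^*)=\beta$.*

*(ii) Let $M$ be a finite model in which some facts are declared erased. Let $\mathrm{er}$ be the sum, over all symbols, of the measure of the erased tuples. If every set of at most $b$ unerased facts is realizable in $M^*$, then $\Phi(M)\le\beta+K\cdot\mathrm{er}$.*

It is essential that the signature, $\Phi$ and $K$ do not depend on $\beta$. The proof occupies this section.

### 3.1. The verifier

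Write $\beta=\sum_{j\ge1}\delta_j32^{-j}$ in base 32. For a word $d$ of $k$ digits, put $\mathrm{val}(d)=\sum_jd_j32^{-j}$. Let $\mathcal L$ consist of the words $d$ for which some branch of the machine for $\beta$, on input $32^k$, outputs at least $\mathrm{val}(d)-32^{-k}$. Every prefix of $(\delta_j)$ lies in $\mathcal L$, and
$$d\in\mathcal L\ \Longrightarrow\ \mathrm{val}(d)\le\beta+32^{-k}.\tag{2}$$
The language $\mathcal L$ is accepted in nondeterministic time $O(2^{C'k})$, where $C'$ depends only on $C$.

We use the following form of the PCP theorem.

**Theorem** (Ben-Sasson and Viola [4, Theorem 1.1]). *Let $\mathcal L$ be accepted in nondeterministic time $T=T(k)\ge k$. From a word $d$ of length $k$ one can compute, in time $\mathrm{poly}(k,\log T)$, a circuit mapping each $z\in\{0,1\}^l$ to a list of addresses in $\{0,1\}^l$, and a 3-CNF formula in the bits stored at those addresses. Here $2^l\le T\,\mathrm{polylog}\,T$. If $d\in\mathcal L$, some assignment of bits to addresses satisfies the formula for every $z$. Otherwise every assignment fails for at least half of all $z$.*

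Let a string $\omega$ specify $z$ and one clause of the formula. We obtain an integer $m=m(C)\ge10$, together with a polynomial $p$ and an integer $k_0$ depending on $\beta$, such that the following holds for $k\ge k_0$.

From $d$ and $\omega\in(\{0,1\}^k)^m$ one can compute in polynomial time a clause $\kappa(d,\omega)$ of three literals. Its variables are named by elements of $(\{0,1\}^k)^m$. If $d\in\mathcal L$, the clauses $\kappa(d,\omega)$ are simultaneously satisfiable. Otherwise every assignment falsifies $\kappa(d,\omega)$ for at least a $1/p(k)$ fraction of all $\omega$.

Consider the following algorithm on input $(d,y,\omega)$, where $y\in\{0,1\}^k$. For each literal of $\kappa(d,\omega)$ it reports the sign, and the set of $i\in[m]$ for which block $i$ of the variable's name equals $y$. If $k<k_0$, it reports empty sets. The set of possible outputs depends only on $m$.

Run this algorithm on a one-tape universal machine with polynomial overhead, whose alphabet and states depend only on $m$. Cells and time steps are numbered from 1. Initially the head is on cell 1, one track holds the program followed by blanks, and another track holds the $j$th letters of $d$, $y$ and the blocks of $\omega$ in cell $j\le k$. The content of a cell includes the state if the head is there.

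Enlarging $p$, we may assume that by time $p(k)$ the machine has halted on cell 1, with the output recorded in its state. We also assume that $p(k)$ exceeds $k$ and the length of the program.

### 3.2. The model $M^*$ and the statistic

There are three *clock sorts* $L_0,L_1,L_2$, each a copy of $[0,1]$. Partition $L_a$ into intervals $I_i$, for $i\ge3$ and $i\equiv a\pmod 3$, so that $I_i$ contains an interval $I_i'$ of length $i^{-2}$. A point of $I_i$ has *number* $\lfloor i/3\rfloor$.

There are $m+1$ *string sorts* $X_0,\dots,X_m$, each a copy of $\{0,1\}^{\mathbb N}$ with the uniform measure.

The symbols are listed below, with one copy for each applicable choice of sorts. Here $u\in L_a$ and $v\in L_{a+1}$, with indices modulo 3, and $\ell\in L_0$ has number $j$.

- $\mathrm{start}(\ell)$ is the indicator of $I_3'$.
- For $u\in I_i$, $\mathrm{succ}(u,v)$ indicates that $v\in I'_{i+1}$, and $\mathrm{aux}(u,v)$ indicates that $v\le1/(i+1)$.
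- $\mathrm{dig}(\ell)=\delta_j$, and $\mathrm{bit}(\ell,x)$ is the $j$th bit of $x$.
- For $x,y$ of different string sorts, $\mathrm{eq}(\ell,x,y)$ indicates that $x$ and $y$ agree in their first $j-1$ bits.
- $\mathrm{pay}(x_1,\dots,x_{10})=\delta_i$, where $i$ is the first position at which one of the five pairs $(x_1,x_2),\dots,(x_9,x_{10})$ disagrees. It is $0$ if there is no such position.
- For $\tau\in L_1$ and $c\in L_2$, $\mathrm{tab}(\ell,\tau,c,x_0,\dots,x_m)$ is the content of a tape cell. The numbers of $\tau$ and $c$ give the time and the cell. The input consists of the length-$j$ prefixes of $(\delta_i),x_0,\dots,x_m$.
- For each $j\ge k_0$ fix an assignment satisfying all clauses $\kappa(\delta_1\cdots\delta_j,\omega)$. Then $\mathrm{ch}(\ell,x_1,\dots,x_m)\in\{1,2,3\}$ is the position of the first true literal in the clause indexed by the length-$j$ prefixes of $x_1,\dots,x_m$. For $j<k_0$ it is $1$.

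In any model, put $\deg(u)=\mathbb E_v\,\mathrm{succ}(u,v)$ and $z(u)=\mathbb E_v\,\mathrm{aux}(u,v)$. Let $\Psi$ be the sum of the following terms over all applicable choices of sorts:
$$(\mathbb E\,\mathrm{start}-\tfrac19)^2,\qquad \mathbb E\,\mathrm{start}(u)(z(u)-\tfrac14)^2,\qquad \mathbb E(\deg(u)-z(u)^2)^2,$$
$$\mathbb E\,\mathrm{succ}(u,v)\big((1+z(u))z(v)-z(u)\big)^2,\qquad \mathbb E_{\ell,y}\Big(\mathbb E_x\,\mathrm{eq}(\ell,x,y)(-1)^{\mathrm{bit}(\ell,x)}\Big)^2 .$$
Expanding the products with independent points shows that $\Psi$ is a statistic. Define
$$\Phi=\tfrac1{31}\mathbb E\,\mathrm{pay}-K\Psi,$$
where $K$ is a large integer.

In $M^*$ every term of $\Psi$ vanishes. The first disagreement among the five pairs occurs at position $i$ with probability $31\cdot32^{-i}$. This proves (i).

Let $M$ be as in (ii), and take any $\varepsilon>\Psi(M)+\mathrm{er}$. It suffices to prove
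$$\tfrac1{31}\mathbb E\,\mathrm{pay}\le\beta+O(\varepsilon).\tag{3}$$
In the rest of this section, $O(\cdot)$ hides constants depending only on $m$. We may assume that $\varepsilon$ is small in terms of $m$. Define $k$ by $32^{-k}\le\varepsilon<32^{1-k}$, and put $n=\lfloor2^{k/10}\rfloor\ge k$.

### 3.3. Finding a clock in $M$

Run a random walk $u_3,u_4,\dots,u_{3n+2}$. Choose $u_3$ conditioned on $\mathrm{start}(u_3)=1$, and choose $u_i$ conditioned on $\mathrm{succ}(u_{i-1},u_i)=1$. The walk stops with failure at $u_i$ in either of two cases:

- the fact used to choose $u_i$ is erased, or $3\mid i$ and $\mathrm{dig}(u_i)$ is erased;
- one of the applicable quantities $z(u_3)-\frac14$, $\deg(u_i)-z(u_i)^2$ and $(1+z(u_{i-1}))z(u_i)-z(u_{i-1})$ exceeds $\varepsilon^{1/4}$ in absolute value.

The map $z\mapsto z/(1+z)$ is 1-Lipschitz on $[0,1]$. So until failure we have $|z(u_i)-\frac1{i+1}|\le i\varepsilon^{1/4}$, and hence
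$$\deg(u_i)\ge(i+1)^{-2}-3\varepsilon^{1/4}\ge\tfrac12(i+1)^{-2}.$$
Also $\mathbb E\,\mathrm{start}\ge\frac1{18}$. Thus the walk is well defined, and the conditional law of $u_i$ given the past has density at most $2i^2$. By Markov's inequality, the total failure probability is $O(n^5\varepsilon^{1/2})<\frac12$.

Let $f\ge0$ be a function of at most three clock variables of different sorts, with $\mathbb Ef\le\varepsilon$. The density bound gives
$$\mathbb E\Big[\mathbf 1_{\rm success}\sum_{i_1,i_2,\dots}\frac{f(u_{i_1},u_{i_2},\dots)}{(i_1i_2\cdots)^4}\Big]=O(\varepsilon).$$
Apply this to the erasure probabilities of bit, eq, tab and ch, conditioned on their clock arguments. Apply it also to the terms of the last type in $\Psi$, conditioned on $\ell$. By Markov's inequality we can fix a successful walk on which all these functions satisfy
$$f(u_{i_1},u_{i_2},\dots)=O\big((i_1i_2\cdots)^4\varepsilon\big)\quad\text{for all indices.}\tag{4}$$

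Put $\ell_j=u_{3j}$, $\tau_j=u_{3j+1}$ and $c_j=u_{3j+2}$. Let $d=(\mathrm{dig}(\ell_j))_{j\le k}$. The *word* of a string point $x$ is $(\mathrm{bit}(\ell_j,x))_{j\le k}$.

We will repeatedly realize short pieces of the walk in $M^*$. Its succ facts force consecutive points into consecutive intervals $I_i$, and its start fact forces $u_3$ into $I_3$.

### 3.4. The payoff is at most $\mathrm{val}(d)+O(\varepsilon)$

Call a pair $(x,y)$ from different string sorts *$j$-clean* if its bit and eq facts at $\ell_1,\dots,\ell_j$ are unerased. By (4), a random pair fails to be $j$-clean with probability $O(j^5\varepsilon)$.

For a $j$-clean pair, $\mathrm{eq}(\ell_j,x,y)=1$ exactly when the two words agree in their first $j-1$ places. This follows by induction on $j$, since each step involves boundedly many unerased facts, and these are realizable in $M^*$.

Let $\mu_a(w)$ be the measure of the points of $X_a$ whose word begins with $w$. Suppose that the word of $y\in X_{a'}$ begins with $w$, where $|w|=j-1$ and $a'\ne a$. Then $\mathbb E_{x\in X_a}\mathrm{eq}(\ell_j,x,y)(-1)^{\mathrm{bit}(\ell_j,x)}$ differs from $\mu_a(w0)-\mu_a(w1)$ by at most the probability that $(x,y)$ is not $j$-clean. So (4) gives
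$$\sum_{|w|=j-1}\mu_{a'}(w)\big(\mu_a(w0)-\mu_a(w1)\big)^2=O(j^5\varepsilon).$$
If every word of length $j-1$ has measure at least $2^{-j}$ in every string sort, it follows that $|\mu_a(w0)-\mu_a(w1)|\le K'2^j\sqrt\varepsilon$, with $K'=O(1)$. Since $4^k\sqrt\varepsilon$ is small, induction on $j$ yields
$$|\mu_a(w)-2^{-j}|\le K'2^j\sqrt\varepsilon\le2^{-j-1}\qquad(|w|=j\le k).\tag{5}$$

Hence the words of a random pair agree in their first $j$ places with probability
$$2^{-j}+\sum_{|w|=j}(\mu_a(w)-2^{-j})(\mu_{a'}(w)-2^{-j})=2^{-j}\big(1+O(16^j\varepsilon)\big).$$
The errors of order $\sqrt\varepsilon$ have cancelled. All five pairs agree in their first $j$ places with probability $a_j=32^{-j}+O(2^{-j}\varepsilon)$.

Suppose that the first disagreement is at position $j\le k$, all five pairs are $j$-clean, and the pay fact is unerased. Then realizability gives $\mathrm{pay}=d_j$. By independence, the probability that one pair is not $j$-clean while the other four agree in their first $j-1$ places is $O(j^516^{-j}\varepsilon)$. Therefore
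$$\tfrac1{31}\mathbb E\,\mathrm{pay}\le\sum_{j\le k}\frac{d_j(a_{j-1}-a_j)}{31}+a_k+O(\varepsilon)=\mathrm{val}(d)+O(\varepsilon).$$
By (2), the inequality (3) will follow once we show that $d\in\mathcal L$.

### 3.5. The word $d$ lies in $\mathcal L$

Choose $k_1$ large in terms of $\beta$, and then choose $b$ large. If $k\le k_1$, the walk up to $\ell_k$ and its dig facts are jointly realizable. Then $d=\delta_1\cdots\delta_k\in\mathcal L$. So assume that $k>k_1$. In particular, $2p(k)\le n$.

Write $\bar x=(x_1,\dots,x_m)$. Call $(y,\bar x)\in X_0\times\dots\times X_m$ *clean* if the following are all unerased:

- its bit facts at $\ell_1,\dots,\ell_k$;
- the fact $\mathrm{ch}(\ell_k,\bar x)$;
- the facts $\mathrm{tab}(\ell_k,\tau_i,c_j,y,\bar x)$ for $i,j\le2p(k)$.

By (4), the unclean tuples have measure at most $\mathrm{poly}(k)\varepsilon$.

For a clean tuple, $\mathrm{tab}(\ell_k,\tau_{p(k)},c_1,y,\bar x)$ shows the correct output on $d$ and the words of $y,\bar x$. To see this, first consider time $\tau_1$. Each of the following deductions uses at most $b$ unerased facts.

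- An initial piece of the walk determines the program, the first blank after it, and the head. A blank on the program track, with no head, propagates to the right.
- The points $c_k$ and $\ell_k$ have the same number in any realization of the walk between them. So $c_k$ carries input, and similarly $c_{k+1}$ does not. Presence of input propagates to the left, and absence propagates to the right.
- For the same reason, the input at $c_j$, for $j\le k$, agrees with the dig and bit facts at $\ell_j$.

Thus the first row is correct. The local transition rule now shows, by induction on $i$, that row $i$ is correct on the cells $j\le2p(k)-i+1$.

By (5) and averaging, we can choose for each $w\in\{0,1\}^k$ a point $y_w\in X_0$ with word $w$ such that the following holds. Outside a set of measure $2^{k+1}\mathrm{poly}(k)\varepsilon$, every $\bar x$ is clean with all the $y_w$. Call such an $\bar x$ *good*. By (5) again, the fraction of strings $\omega$ that are not the tuple of words of any good $\bar x$ is at most
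$$2^{m+k+1}\mathrm{poly}(k)\,\varepsilon<1/p(k).$$

For every other $\omega$, choose a good $\bar x$ with words $\omega$, and select literal number $\mathrm{ch}(\ell_k,\bar x)$ of $\kappa(d,\omega)$. Suppose that $\bar x$ and $\bar x'$ select opposite literals of a variable $(w_1,\dots,w_m)$. Consider their two ch facts, and the $2m$ facts showing the outputs for $(y_{w_i},\bar x)$ and $(y_{w_i},\bar x')$. Realize these facts in $M^*$.

The outputs say that the two literals selected in $M^*$ have opposite signs and the same variable, because block $i$ of each name equals the prefix of the image of $y_{w_i}$. But both literals are true in one assignment, namely the one fixed for the number of the image of $\ell_k$. This is a contradiction.

So some assignment satisfies all the selected literals. It falsifies less than a $1/p(k)$ fraction of the clauses, and hence $d\in\mathcal L$. This proves Proposition 4. ∎

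## 4. A template of density exactly $\alpha$

Fix $C$ and $\eta$, and let $\alpha\in\mathcal N_C\cap[\eta,1-\eta]$. From now on, asymptotic notation refers to $r\to\infty$, with constants depending only on $C$ and $\eta$.

### 4.1. Constants and paddings

Apply Proposition 4 with exponent $2C+1$. Add one more sort, with a unary $0/1$ symbol $R_0$ that $\varphi$ ignores. In $M^*$ this sort is $[0,1]$, and $R_0$ is the indicator of $[0,\frac12]$. Proposition 4 remains true. This sort is needed only for the stability number.

Number the sorts $1,\dots,s$. We may assume that $h\ge2$ and, by averaging, that $\varphi$ is invariant under permuting the points within each sort. Let $c_0$ be the number of facts on a sample.

Choose rationals $\rho>0$ and $\rho_0$ such that every value of $\rho_0+\rho\varphi$ has the form $1-1/q$ for an integer $q\ge2$. This is possible because the positive rationals $\max\varphi+1-\varphi$ can be scaled simultaneously to unit fractions.

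Fix a set $Z$ whose size $N$ is a sufficiently large common multiple of $2$ and these integers $q$. On $Z$ fix:

- distinct balanced complete bipartite graphs $\Gamma_\sigma$, one for each value $\sigma$ of a symbol;
- a balanced complete $q$-partite graph $\Gamma^{(q)}$ for each $q$.

Choose integers
$$N_2>\frac{2^{N+3}\,h!^s}{\rho N^2},\qquad N_1\ge2(\rho K+c_0)N_2N^2.\tag{6}$$

Define $t$ by $\lambda^r_{t-2}<\alpha\le\lambda^r_{t-1}$. The product formula for $\lambda_n^r$ gives
$$t=\Theta(r^2),\qquad\lambda^r_{n+1}-\lambda^r_n=\Theta(r^{-2})\quad\text{for }n=t+O(1).\tag{7}$$

Place $Z$ inside $[t]\setminus[s]$. In $[t]\setminus([s]\cup Z)$ choose pairwise disjoint sets, called *paddings*:

- for each symbol $R$, choose $N_1$ paddings of size $r-2-|I_R|$;
- choose $N_2$ *payoff paddings* of size $r-2-sh$.

The paddings have total size $O(r)$. An $r$-subset of $[t]$ is *admissible* if fewer than $r/2$ of its elements lie in paddings.

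### 4.2. The template

Let $B$ be a family of admissible $r$-sets that is invariant under the permutations of $Z$. Let $M^*$ be a model from Proposition 4. Both will be chosen below.

The infinite $r$-graph $T$ is obtained from $[t]$ by replacing each $i\le s$ with the space of sort $i$ in $M^*$. Each $i>s$ remains a single vertex. Let $\mathrm{pr}:V(T)\to[t]$ be the projection. There are three kinds of edges.

- *Ordinary edges* are the $r$-sets that project onto a member of $B$.
- *Fact edges* are the sets $\bar x\cup\{z,z'\}\cup W$, where $W$ is a padding of $R$, $\bar x$ is an argument tuple of $R$, and $zz'\in\Gamma_{R(\bar x)}$.
- *Payoff edges* are the sets $Y\cup\{z,z'\}\cup W$, where $W$ is a payoff padding, $Y$ has $h$ points of each sort, and $zz'\in\Gamma^{(q)}$ with $1-1/q=\rho_0+\rho\varphi(Y)$.

For a probability vector $y$ on $[t]$, write $y^W=\prod_{i\in W}y_i$ and $\zeta=\sum_{z\in Z}y_z$. Summing over the corresponding paddings, define
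$$A_1(y)=\sum_{R,W}r!\,y^Wy^{I_R}\frac{\zeta^2}4,\qquad A_2(y)=\sum_{W\text{ payoff}}r!\,y^W\frac{\zeta^2}2\prod_{i\le s}\frac{y_i^h}{h!}.$$
For $\gamma\in[0,1]$ put
$$P^\gamma(y)=P_B(y)+A_1(y)+(\rho_0+\rho\gamma)A_2(y),\qquad\Lambda(\gamma)=\max_yP^\gamma(y).$$
The function $\Lambda$ depends on $B$ but not on $M^*$. By the symmetry of $B$ and Maclaurin's inequality, the maximum is attained at some $y$ that is constant on $Z$. If the parts of $T$ have such weights $y$, then $r$ independent points form an edge with probability exactly $P^{\Phi(M^*)}(y)$.

Call $y$ *balanced* if $|y_i-1/t|\le r^{-4}$ for all $i$. Put $\nu=r!/t^r$. At a balanced $y$, every monomial of degree $r$ equals $(1+o(1))t^{-r}$. So (6) gives
$$2^{N+1}\nu/\rho<A_2(y)\le N_2N^2\nu\qquad\text{for balanced }y.\tag{8}$$

### 4.3. Choosing $B$ and $\beta$

Let $\mathbb K$ be the complete $r$-graph on $[t]$. Let $B^+$ consist of $B$ and the $O(1)$ sets $I_R\cup\{z,z'\}\cup W$, where $W$ is a padding of $R$ and $z,z'\in Z$ are distinct. Every edge of $T$ on which $\mathrm{pr}$ is injective projects onto a member of $B^+$.

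**Lemma 5.** *For large $r$ there are $B$, $\theta\in[0,1]$ and $\beta\in\mathcal N_{2C+1}\cap[0,1)$ such that $\Lambda(\beta)=\alpha$, $\theta\lambda_t^r=\alpha+O(r^{-10})$, and*
$$P_{B^+_S}(y)\le\theta P_{\mathbb K_S}(y)+2r^{-10}\tag{9}$$
*for every 3-set $S\subseteq[t]$ and every probability vector $y$.*

*Proof.* Give each orbit of $r$-sets under the permutations of $Z$ an independent uniform label in $[0,1]$. Each orbit has at most $2^N$ members. Let $G^\theta$ be the union of the orbits with label at most $\theta$.

Fix $S$, $\theta$ and $y$. Then $P_{G_S^\theta}(y)$ has mean $\theta P_{\mathbb K_S}(y)$. It is a sum of independent variables whose ranges have total length at most 1. By the AM–GM inequality, each range has length at most $2^N(r-3)!/(r-3)^{r-3}\le e^{-r/2}$. By Hoeffding's inequality, a deviation of $r^{-11}$ has probability at most $2\exp(-2r^{-22}e^{r/2})$.

These polynomials are monotone in $\theta$ and $r$-Lipschitz in $y$ for the $\ell_1$ norm. A union bound over a net of $\exp(r^{O(1)})$ triples $(S,\theta,y)$ therefore gives distinct labels such that
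$$|P_{G_S^\theta}(y)-\theta P_{\mathbb K_S}(y)|\le r^{-10}\qquad\text{for all }S,\theta,y.$$
Conditioning on three sampled vertices gives the same bound for $S=\emptyset$.

Let $B^\theta$ consist of the admissible members of $G^\theta$. Then (9) holds for $B=B^\theta$, since each additional edge of $B^+$ contributes at most $e^{-r/2}$.

By AM–GM, $A_1$ and $A_2$ are at most $r^{O(1)}e^{-r}$. For the uniform vector $\mathbf u$, the inadmissible sets have probability at most $2^r(O(r)/t)^{r/2}$. Hence for $B=B^\theta$,
$$P^\gamma(y)\le\theta P_{\mathbb K}(y)+O(r^{-10}),\qquad\Lambda(\gamma)=\theta\lambda_t^r+O(r^{-10}).$$
Maclaurin's inequality between the second and $r$th symmetric means gives
$$P_{\mathbb K}(y)\le\lambda_t^r\big(1-\|y-\mathbf u\|_2^2\big)^{r/2}.$$
So whenever $\theta\ge\eta/2$, every maximizer of $P^\gamma$ has $\|y-\mathbf u\|_2^2=O(r^{-11})$ and is balanced.

As $\theta$ increases from 0 to 1, orbits are added one at a time. By (7), $\Lambda(0)$ starts below $\alpha$ and ends above $\alpha$. Let $B=B^\theta$ be the last family with $\Lambda(0)\le\alpha$. Let $y$ maximize $P^0$ for the next family. This $y$ is balanced, so the additional orbit contributes at most $2^{N+1}\nu$. By (8), this is less than $\rho A_2(y)$. Therefore $\Lambda(1)>\alpha$ for $B$.

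By continuity, $\Lambda(\beta)=\alpha$ for some $\beta\in[0,1)$. It follows that $\theta\lambda_t^r=\alpha+O(r^{-10})$. All maximizers are balanced, so (8) gives $\Lambda(\gamma')-\Lambda(\gamma)\ge\nu(\gamma'-\gamma)$ for $\gamma'\ge\gamma$.

It remains to approximate $\beta$. On input $n$, run the machine for $\alpha$ on $\lceil2n/\nu\rceil$, obtaining a rational $\alpha'$. Output the largest $\gamma\in\{0,\frac1{2n},\dots,1\}$ with $\Lambda(\gamma)\le\alpha'$, or $0$ if there is none. Every output is at most $\beta$, and some output is at least $\beta-1/n$.

By Tarski's quantifier elimination, the condition $\Lambda(\gamma)\le\alpha'$ is a fixed Boolean combination of polynomial inequalities over $\mathbb Z$. It can be tested in time quadratic in the bit length of $(\gamma,\alpha')$. The total time is at most a constant, depending on $\alpha$ and $r$, times $n^{2C+1}$. ∎

Fix these $B,\theta,\beta$. Take $M^*$ and $b$ from Proposition 4 for this $\beta$, and let $T$ be the resulting template. It carries a probability measure with edge probability $\alpha$.

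Sample $n$ independent points of $T$, and form the $r$-graph on $[n]$ whose edges are the index sets of edges of $T$. It maps to $T$ and has expected density $\alpha$. Consequently
$$F\not\to T\ \Longrightarrow\ \pi(F)\ge\alpha.\tag{10}$$

### 4.4. A local criterion for density at most $\alpha$

Let $g$ map vertices of an $r$-graph to $[t]$. Call $v$ *special* if $g(v)\le s$. A set $E$ of edges is *thin* for $g$ if its special vertices can be coloured with $r$ colours so that no edge of $E$ contains two special vertices of the same colour. We say that $g$ *lifts on* $E$ if there is a homomorphism $f:E\to T$ with $\mathrm{pr}\circ f=g$.

**Lemma 6.** *Let $H$ be a finite $r$-graph in which every pair lies in an edge, and let $x$ be a probability vector on it. Let $g:V(H)\to[t]$ be such that the weights $y_i=x(g^{-1}(i))$ are balanced. If $g$ lifts on every thin set of at most $N^2(b+c_0+1)$ edges, then $P_H(x)\le\alpha$.*

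*Proof.* A single edge is thin. So every edge of $H$ has the same projection as an ordinary, fact or payoff edge of $T$, and we name it accordingly. Since every pair lies in an edge, $g^{-1}(i)$ is a single vertex for each $i>s$. We identify it with $i$.

Define a finite model $M$ on the sets $g^{-1}(i)$, $i\le s$, with normalized weights. For an argument tuple $\bar x$ of $R$ and a padding $W$ of $R$, let
$$\Gamma(\bar x,W)=\{zz':z,z'\in Z,\ \bar x\cup\{z,z'\}\cup W\in H\}.$$
Every set of fact edges is thin, since we can colour by sort. So $\Gamma(\bar x,W)$ is contained in some $\Gamma_\sigma$. If equality holds for some $W$, choose one such $W$, set $R(\bar x)=\sigma$, and call the corresponding edges the *witnesses* of this fact. Otherwise define $R(\bar x)$ arbitrarily and declare it erased.

The graphs $\Gamma_\sigma$ are pairwise incomparable, so a lift on the witnesses of a fact realizes that fact in $M^*$. Proposition 4 therefore gives $\Phi(M)\le\beta+K\cdot\mathrm{er}$.

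We bound the three contributions to $P_H(x)$. We use the fact that a complete $q$-partite graph on $Z$ has $\sum y_zy_{z'}\le(1-1/q)\zeta^2/2$, where the sum is over its edges.

*Ordinary edges* contribute at most $P_B(y)$.

*Fact edges* contribute at most $A_1(y)-\frac12N_1\nu\cdot\mathrm{er}$. Indeed, an erased tuple misses an edge of some $\Gamma_\sigma$ in each of its $N_1$ paddings.

For *payoff edges*, let $Y$ be a sample with distinct points and no erased fact. Its witnesses, together with the payoff edges containing $Y\cup W$, have only $sh\le r$ special vertices. They therefore form a thin set. A lift shows that the pairs $zz'$ in these payoff edges lie in $\Gamma^{(q)}$, where $1-1/q=\rho_0+\rho\varphi(Y)$. Samples with a repeated point give no edges, and $\rho_0+\rho\varphi\ge0$. Samples with an erased fact have probability at most $c_0\cdot\mathrm{er}$. So payoff edges contribute at most $(\rho_0+\rho\Phi(M)+c_0\cdot\mathrm{er})A_2(y)$.

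Adding these bounds and using (6) and (8), we get
$$P_H(x)\le P^\beta(y)+\mathrm{er}\cdot\big((\rho K+c_0)A_2(y)-\tfrac12N_1\nu\big)\le\Lambda(\beta)=\alpha.\qquad∎$$

## 5. A single forbidden hypergraph

### 5.1. Linked pairs

Put $a=sh+2$. A fact edge or payoff edge has at most $a$ vertices outside its padding.

In any $r$-graph, call a 10-subset $D$ of an edge $e$ *exchangeable* if some edge $e'\supseteq e\setminus D$ has a vertex $w\notin e$ that shares an edge with each vertex of $D$. Two distinct vertices are *linked* if they lie in an edge having $a+1$ disjoint exchangeable subsets that avoid both of them. A *clique* is a set of pairwise linked vertices.

Two vertices are linked exactly when they are the images of the roots under a homomorphism from a fixed finite $r$-graph with two roots. To build this gadget, take the edge $e$, the $a+1$ edges $e'$, and the edges joining each $w$ to the vertices of its set $D$, using fresh vertices wherever possible. Hence homomorphisms preserve linked pairs.

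**Lemma 7.** *(i) Linked vertices of $T$ have different projections.*

*(ii) Let $H$ be critical with optimal vector $x$, and let $H^*$ consist of the edges of $H$ that are cliques. Then $P_{H_v^*}(x)\ge\lambda(H)-O(r^{-10})$ for every vertex $v$.*

*Proof.* (i) Suppose that a fact edge or payoff edge $e$ has $a+1$ disjoint exchangeable subsets. One of them, $D$, lies in the padding $W$ of $e$. An edge $e'\supseteq e\setminus D$ has at least $r/2$ vertices in $W$. So it is not ordinary, and its padding is $W$. Then $e'=e$, a contradiction. Thus every linked pair lies in an ordinary edge.

(ii) Draw $r-1$ independent vertices, and split the first $10(a+3)$ of them into blocks of ten. Suppose that together with $v$ they form an edge outside $H^*$. Then some block is not exchangeable. Every pair of vertices lies in an edge, so this block is the only completion of the other $r-10$ vertices to an edge. By (F2), this has probability at most $10!\,r^{-10}$ for each block. ∎

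### 5.2. Obstructions

Let $J$ be a finite $r$-graph. A *good colouring* of $U\subseteq V(J)$ is a map $g:U\to[t]$ that gives linked vertices different colours and lifts on every thin set of edges of $J[U]$.

Call $J$ an *obstruction* if it has one of the following.

**Type 1.** A clique $Q$ containing an edge, with $t-2\le|Q|\le t+1$, such that either $|Q|=t+1$ or some $v\in Q$ satisfies
$$\lambda(J[Q]_v)>\theta\lambda_{t-1}^{r-1}+2r^{-10}.$$

**Type 2.** A set $U=Q_0\cup\dots\cup Q_l$ with no good colouring. Here each $Q_j$ is a clique of size $t$, the clique $Q_0$ contains an edge, and each later $Q_j$ shares at least $t-2$ vertices with an earlier one.

**Lemma 8.** *There is $n_0=n_0(\alpha,r)$ such that every finite $r$-graph $H$ with $\lambda(H)>\alpha$ contains an obstruction on at most $n_0$ vertices.*

*Proof.* In this proof, "bounded" means bounded in terms of $\alpha$ and $r$. We may assume that $H$ is critical, with optimal vector $x$. Any bounded vertex set, together with a gadget for each of its linked pairs, spans a bounded subgraph. Suppose that none of the bounded subgraphs arising below is an obstruction.

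*Step 1: minimum degree.* Fix $v$, and let $N(v)$ be the set of vertices linked to $v$. The vertices of a critical subgraph of $H_v^*$ given by (F2), together with $v$, form a clique $Q$ containing an edge. Since there is no obstruction of type 1, we have $|Q|\le t$. We claim that
$$\lambda(H_v^*)\le\theta\lambda_{t-1}^{r-1}+2r^{-10}.$$
For $|Q|\ge t-2$, this again holds because there is no obstruction of type 1. For $|Q|\le t-3$ we have $\lambda(H_v^*)\le\lambda_{t-4}^{r-1}$, and (1), (7) and Lemma 5 give
$$(1-\tfrac1t)^{r-1}\lambda_{t-4}^{r-1}=\lambda^r_{t-3}\big(1+O(r^{-3})\big)<\theta\lambda_t^r=(1-\tfrac1t)^{r-1}\theta\lambda_{t-1}^{r-1}.$$
This proves the claim. By Lemma 7(ii),
$$\alpha-O(r^{-10})\le x(N(v))^{r-1}\lambda(H_v^*)\le\Big(\frac{x(N(v))}{1-1/t}\Big)^{r-1}\big(\alpha+O(r^{-10})\big).$$
Taking $(r-1)$th roots gives
$$x(N(v))\ge1-1/t-r^{-10}.\tag{11}$$

*Step 2: bounded sets have good colourings.* By (11), any $t-1$ vertices have a common linked neighbour. So an edge of $H^*$ extends to a $t$-clique $Q_0$.

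Let $Q$ be a $t$-clique and let $v\notin Q$. Suppose that two vertices $q,q'\in Q$ are not linked to $v$. Replace $q$ by a common neighbour $w$ of $(Q\setminus\{q,q'\})\cup\{v\}$. Then replace $q'$ by a common neighbour of $(Q\setminus\{q,q'\})\cup\{w\}$. The new clique has fewer vertices not linked to $v$. Once at most one such vertex remains, a single exchange brings $v$ into the clique.

Thus each vertex is reached from $Q_0$ by a chain of at most $t$ further cliques, each sharing at least $t-2$ vertices with the previous one. Every bounded set therefore lies in a bounded set $U$ of the form used in type 2. Hence it has a good colouring.

*Step 3: the global partition.* By Step 2, the graph of linked pairs is $K_{t+1}$-free. By (11) and (F3), it has a partition into independent sets $V_1,\dots,V_t$. By (11),
$$1/t-tr^{-10}\le x(V_i)\le1/t+r^{-10}.$$
So these weights are balanced. Moreover, each vertex is linked to all vertices outside its own part, except for a set of weight at most $(t+1)r^{-10}$. A greedy choice shows that any two vertices in the same part are linked to all vertices of a common $(t-1)$-clique.

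For a permutation $\sigma$ of $[t]$, let $g_\sigma$ equal $\sigma(i)$ on $V_i$. Since $P_H(x)>\alpha$, Lemma 6 gives a bounded set $E_\sigma$ of edges that is thin for $g_\sigma$ and on which $g_\sigma$ does not lift.

Form a bounded set from $Q_0$ and the vertices of all the $E_\sigma$. For each of these vertices $v$, add a $(t-1)$-clique linked both to $v$ and to the vertex of $Q_0$ in the same part as $v$. A good colouring of the resulting set agrees with some $g_\sigma$ on $Q_0$. The added cliques force it to agree with $g_\sigma$ on $E_\sigma$. So it does not lift on $E_\sigma$, a contradiction. ∎

### 5.3. Products of obstructions

The product $J_1\times\dots\times J_p$ has vertex set $\prod_iV(J_i)$. An $r$-set is an edge if every coordinate projection maps it onto an edge.

**Lemma 9.** *No product of obstructions has a homomorphism to $T$.*

*Proof.* Suppose that $f:J_1\times\dots\times J_p\to T$ is a homomorphism. Colour each point of the product by $\mathrm{pr}\circ f$. Two points that are linked in every coordinate are linked in the product, because the gadget homomorphisms combine. By Lemma 7(i), such points have different colours.

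Put $n=t-2$. In each factor choose an $n$-subset of $Q$ or $Q_0$ containing an edge. Identify it with $[n]$ so that $[r]$ is an edge. Points of $[n]^p$ that differ in every coordinate then have different colours.

*Step 1: one coordinate dominates.* For this step, name the colour of the constant point $(u,\dots,u)$ by $u$. Call the other two colours *spare*. The colour of any point of $[n]^p$ is either one of its entries or spare.

For $A\subseteq[p]$, let $c_A(u,v)$ be the colour of the point equal to $u$ on $A$ and to $v$ on the complement $\bar A$. Put
$$D(A)=\{u\in[n]:c_A(u,v)=u\text{ for some }v\ne u\}.$$
The sets $D(A)$ and $D(\bar A)$ are disjoint, since witnesses for a common element would differ in every coordinate. If $u\notin D(A)$, $v\notin D(\bar A)$ and $u\ne v$, then $c_A(u,v)$ is spare.

The complements of $D(A)$ and $D(\bar A)$ cover $[n]$. If both had at least three elements, we could choose three disjoint such pairs $(u,v)$. They would need three different spare colours. So one of $A,\bar A$ is *winning*, meaning that its set $D(\cdot)$ has at least $n-2$ elements.

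The set $[p]$ is winning and $\emptyset$ is not. Let $A$ be a minimal winning set. Suppose that $A$ splits into nonempty sets $A_1,A_2$, and put $A_3=\bar A$. Then $\bar A_1,\bar A_2,\bar A_3$ are all winning. Choose distinct $u_1,u_2,u_3\in\bigcap_jD(\bar A_j)$.

Consider the point equal to $u_j$ on $A_j$ for $j=1,2,3$. For each $j$, it differs in every coordinate from a witness for $u_j\in D(\bar A_j)$. So its colour is spare. The three cyclic shifts of $(u_1,u_2,u_3)$ now need three different spare colours, a contradiction. Hence $A=\{i\}$ for some $i$.

*Step 2: rows and columns.* Put $J=J_i$. For $v\in V(J)$ and $j\in[n]$, write $(v,j)$ for the point with entry $v$ in coordinate $i$ and entry $j$ elsewhere. Let $c(v,j)\in[t]$ be its colour. Since $[r]$ is an edge in every factor,
$$\{f(v,\chi(v)):v\in e\}\in T\quad\text{for every }e\in J\text{ and every bijection }\chi:e\to[r].\tag{12}$$

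Let $Q$ be a clique of $J$, and view $Q\times[n]$ as a grid with rows indexed by $Q$. Two cells of the same colour share a row or a column. So every colour class lies in a row or in a column. Call a colour that occurs a *row colour* if its class lies in a row, and a *column colour* otherwise.

Suppose that there are at most four column colours. Then every row contains a row colour of its own, and there are at most $t$ colours in total. Hence:

- $|Q|\le t$;
- if $|Q|=t$, every row is monochromatic;
- if $|Q|\ge t-2$, there are at most two column colours, at most two rows have more than one row colour, and no row has more than three.

This supposition holds for the distinguished clique $Q$ or $Q_0$ of $J$. Indeed, each of the at least $t-4$ colours in $D(\{i\})$ occurs twice in one row.

*Step 3: $J$ is not of type 2.* Suppose that it is. All rows of $Q_0$ are monochromatic. If a $t$-clique has $t-2$ monochromatic rows, it has at most two column colours, so all its rows are monochromatic. By induction, $g(v)=c(v,j)$ is independent of $j$ for all $v\in U$. Comparing two different columns shows that $g$ gives linked vertices different colours.

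Let $E\subseteq J[U]$ be thin for $g$, with colouring $\chi$ of its special vertices. Put $f'(v)=f(v,\chi(v))$ for special $v$, and $f'(v)=g(v)$ otherwise. For a vertex $v$ that is not special, $f(v,j)=g(v)$ for every $j$, because that part of $T$ is a single vertex.

On each edge of $E$, extend $\chi$ to a bijection onto $[r]$ and apply (12). This shows that $f'$ is a lift. So $g$ is a good colouring of $U$, a contradiction.

*Step 4: $J$ is not of type 1.* Suppose that it is. By Step 2, $|Q|\le t$. Renumber $[r]$ so that no column colour occurs in columns $3,\dots,r$. Let $g(v)$ be a most frequent colour of row $v$ in these columns. Then $g$ is injective on $Q$. All but at most two rows are constant on these columns, and every row $v$ has colour $g(v)$ in at least $(r-2)/3$ of them.

Let $e\subseteq Q$ be an edge, and let $u_1,u_2\in e$ be distinct. Assign $u_1$ and $u_2$ to columns 1 and 2. The other vertices $w\in e$ can be assigned to distinct columns among $3,\dots,r$ in which they have colour $g(w)$, by treating the exceptional rows first. The resulting $r$ colours are distinct, so (12) gives
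$$\{c(u_1,1),c(u_2,2)\}\cup g(e\setminus\{u_1,u_2\})\in B^+.$$

Fix $v\in Q$, and draw $u_1,\dots,u_{r-1}$ independently from any distribution on $Q\setminus\{v\}$. Condition on distinct values of $u_1,u_2$, and on the remaining draws avoiding these two values. The remaining draws are still independent and identically distributed. Apply (9) to their images under $g$, with $S=\{c(u_1,1),c(u_2,2),g(v)\}$. Averaging gives
$$\Pr[\{v,u_1,\dots,u_{r-1}\}\in J]\le\theta\Pr[u_1,\dots,u_{r-1}\text{ distinct}]+2r^{-10}\le\theta\lambda_{t-1}^{r-1}+2r^{-10}.$$
This contradicts the definition of type 1. ∎

## 6. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Let $F$ be the product of all obstructions on at most $n_0$ vertices, one from each isomorphism class. There is at least one, by Lemma 8 applied to a large complete $r$-graph.

The $r$-graph $F$ maps to each of its factors. By Lemma 8, it maps to every $H$ with $\lambda(H)>\alpha$. So $\pi(F)\le\alpha$ by (F1). By Lemma 9 we have $F\not\to T$, so $\pi(F)\ge\alpha$ by (10).

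For the stability number, reweight the extra sort so that $R_0=1$ has probability $w\in(0,\frac12]$. The edge probability of $T$ remains $\alpha$. So for each $w$, large samples from $T$ are $F$-free and, with high probability, asymptotically extremal.

Consider the homomorphism density of two edges sharing $r-1$ vertices. It is the mean square of the codegree of $r-1$ random points. Only the $(r-1)$-subsets of fact edges for $R_0$ can make it depend on $w$, and any edge through such a subset has the same padding $W$. There are three cases.

- If the omitted vertex lies in $W$, the codegree is the weight of that vertex. The total measure of these subsets does not depend on $w$.
- If the omitted vertex lies in $Z$, the codegree is $\zeta/2$. Again the total measure does not depend on $w$.
- For $W\cup\{z,z'\}$, the codegree is proportional to $w\mathbf 1_{zz'\in\Gamma_1}+(1-w)\mathbf 1_{zz'\in\Gamma_0}$.

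The graphs $\Gamma_0$ and $\Gamma_1$ are distinct and have equal size. So this density equals $c+c'(w^2+(1-w)^2)$ for constants $c$ and $c'>0$. It is strictly monotone in $w$.

Homomorphism densities are Lipschitz in normalized edit distance. Therefore $n$-vertex samples for two different values of $w$ are, with high probability, at edit distance at least a positive constant times $n^r$. No finite list of constructions approximates all of them, so the stability number of $F$ is infinite. ∎

*Proof of Corollary 3.* By Theorem 1, the set in question is $\mathcal N\cap(0,1)$.

Suppose that $\mathsf{NE}=\mathsf{coNE}$, and let $\alpha\in\mathcal N\cap(0,1)$. Let $A$ be the set of pairs $(j,n)$, written in binary with $0\le j\le n$, such that some branch of the machine for $\alpha$ outputs at least $j/n$ on input $n$. Then $A\in\mathsf{NE}$, so nonmembership can be certified in time polynomial in $n$.

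Nonmembership of $(j,n)$ implies $\alpha<(j+1)/n$, and it holds for the least $j>\alpha n$. This gives certified upper bounds within $2/n$ of $\alpha$. Hence $1-\alpha\in\mathcal N$.

Conversely, let $A\in\mathsf{NE}$, viewed as a set of positive integers written in binary. Then
$$\alpha=\tfrac14+\tfrac14\sum_{j\in A}j^{-2}\in\mathcal N\cap(0,1).$$
Suppose that $1-\alpha\in\mathcal N$. To certify that $n\notin A$, give a certified upper bound $q\ge\alpha$ and a certified subset $A'\subseteq(A\cap[10n^2])\setminus\{n\}$ such that
$$\tfrac14+\tfrac14\Big(n^{-2}+\sum_{j\in A'}j^{-2}\Big)>q.$$
No such certificate exists if $n\in A$. If $n\notin A$, take $A'=A\cap[10n^2]$ and $q\le\alpha+1/(10n^2)$. The verification takes time polynomial in $n$, so $A\in\mathsf{coNE}$. ∎

By [7, 11], the equality $\mathsf{NE}=\mathsf{coNE}$ is also equivalent to a positive answer to Asser's question [6] of whether first-order spectra are closed under complement.
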